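\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{Zero-cycles on cubic hypersurfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Chow group of zero-cycles of degree zero vanishes for every smooth cubic hypersurface of dimension at least $5$ over a $p$-adic field with $p\neq3$. No assumption is made on the reduction or on the existence of a rational point. For cubic fourfolds we show that the group is killed by $2$. This lowers the bound $10$ in a theorem of Madore and answers, in these dimensions, a question of Colliot-Th\'el\`ene and of Esnault and Wittenberg.
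\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\mathbb Q_p$ and let $X$ be a smooth cubic hypersurface of dimension $d$ over $K$. This article is about the group
$$A_0(X)=\ker[\deg:\CH_0(X)\to\Z].$$
For $d=2$ the Brauer group can force $A_0(X)$ to be non-zero \cite[Ex.~2.8]{CTS}. For $d\geq3$ one has $\mathrm{Br}(X)=\mathrm{Br}(K)$, so this obstruction disappears. The group $A_0(X)$ is known to vanish if $X$ has good reduction (see \cite{Ma03}, \cite{KS}, \cite{Ko04}). For arbitrary reduction, Madore \cite{Ma08} proved that it vanishes if $d\geq10$. Colliot-Th\'el\`ene raised the question of the intermediate dimensions in \cite[\S12.6.2]{CT}. Esnault and Wittenberg treated one diagonal threefold by studying the cohomology of a regular model, and recorded the general question as open \cite[Ex.~2.10]{EW}. We prove the following.

\begin{theorem}[Thm.~\ref{main}]\label{intro-main}
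Let $K$ be a finite extension of $\mathbb Q_p$ with $p\neq3$, and let $X$ be a smooth cubic hypersurface of dimension $d$ over $K$.
\begin{enumerate}
\item If $d\geq5$, then $A_0(X)=0$.
\item If $d=4$, then $2A_0(X)=0$.
\end{enumerate}
\end{theorem}

The theorem does not cover $p=3$, threefolds, or the $2$-torsion of fourfolds, and we do not treat $R$-equivalence. We comment on these cases in Section \ref{s-rest}.

Only the prime $3$ causes difficulty in Theorem \ref{intro-main}, and most of the article is devoted to the next statement.

\begin{theorem}[Thm.~\ref{constant}]\label{intro-constant}
If $p\neq3$ and $d\geq4$, then every homomorphism $\chi:\CH_0(X)\to\Z/3$ is constant on $X(K)$.
\end{theorem}

The starting point is classical (see \cite{Manin}, \cite{Ma08}). If $\chi(x)\neq\chi(y)$, then the intersection of $X$ with the tangent hyperplanes at $x$ and $y$ has no rational point. This intersection is given by a cubic form in $d$ variables, and such a form has a zero if $d\geq10$. For smaller $d$ it can be anisotropic. By an observation of Springer \cite{Sp}, it then defines a norm. We use this norm to choose a model of $X$ adapted to $x$ and $y$, and produce rational equivalences from curves in its special fibre. No regular model is needed.

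The article is organised as follows. In Section \ref{s-prelim} we set up the normal form and the norm attached to $x$ and $y$. In Sections \ref{s-bad} and \ref{s-good} we study plane sections with bad and with good reduction. Together they leave one possible shape for the model. In Section \ref{s-proof} we exclude this shape by means of Kempf's instability theorem and a twisted cubic, and deduce Theorem \ref{intro-main}.

\begin{notation}
We write $\OO$, $\pi$, $k$ for the ring of integers, a uniformiser and the residue field of $K$, and $v$ for the valuation with $v(\pi)=1$. A \emph{principal unit} is a unit congruent to $1$. If $p\neq3$, principal units are cubes. We write $X=\{F=0\}\subset\PP(V)$, and $T_x$ for the tangent hyperplane at $x$ or the corresponding subspace of $V$.

Given a lattice in a subspace $U\subset V$ with $F|_U\neq0$, we scale $F|_U$ to be primitive. Its zero locus modulo $\pi$ is called the \emph{reduction} of $X\cap\PP(U)$.

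Norms on finite-dimensional $K$-vector spaces are ultrametric and real-valued. Any two norms have a common orthogonal basis \cite{GI}, and we use orthogonal bases to extend norms to algebraic extensions of $K$. A form $G$ of degree $r$ is \emph{bounded} by a norm if $|G(u)|\leq\|u\|^r$ for all $u$ over $\bar K$. Equivalently, in an orthogonal basis $(e_i)$, the coefficient of each monomial $u_{i_1}\cdots u_{i_r}$ has absolute value at most $\|e_{i_1}\|\cdots\|e_{i_r}\|$. For a bounded cubic form we have
\begin{equation}\label{perturb}
|dG_u(u')|\leq\|u\|^2\|u'\|,\qquad\text{and}\qquad |G(u+u')-G(u)|<\|u\|^3\ \text{ if }\|u'\|<\|u\|.
\end{equation}
\end{notation}

\section{Characters and anisotropic cubic forms}\label{s-prelim}

\subsection{The exponent of $A_0(X)$}

Let $h\in\CH_0(X)$ be the intersection of $X$ with a line. A curve of degree $r$ in $\PP(V)$ intersects $X$ in the class $rh$. The following lemma is well known.

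\begin{lemma}\label{exponent}
Let $P$ be a closed point of $X$. The class $3P-\deg(P)h$ is killed by $2$ if $d\geq2$, and is zero if $d\geq5$. In particular $6A_0(X)=0$ if $d\geq2$, and $3A_0(X)=0$ if $d\geq5$.
\end{lemma}

\begin{proof}
By taking norms we may assume that $P$ is rational, say $P=(1:0:\dots:0)$. Write $F=u_0^2F_1+u_0F_2+F_3$, with $F_i$ of degree $i$ in the remaining variables. The restriction of $F_2$ to $\{F_1=0\}$ is a quadratic form in $d$ variables. It has a zero over an extension of degree at most $2$, and over $K$ if $d\geq5$. A zero gives a line which meets $X$ in $3P$ or lies in $X$. In both cases $3P=h$ over the field of definition of the line.
\end{proof}

\subsection{Bad pairs}

From now until the end of Section \ref{s-proof} we assume that $p\neq3$ and $d\geq4$. Fix a homomorphism $\chi:\CH_0(X)\to\Z/3$. For a finite extension $L/K$ let $\chi_L$ be the composite of $\chi$ with the norm $\CH_0(X_L)\to\CH_0(X)$. Everything proved for $(K,\chi)$ applies to $(L,\chi_L)$ as well.

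\begin{definition}
A \emph{bad pair} is a pair of points $x,y\in X(K)$ with $\chi(x)\neq\chi(y)$.
\end{definition}

We have $\chi_L(x)=[L:K]\chi(x)$ for $x\in X(K)$. A bad pair therefore stays bad over every extension of degree prime to $3$.

\begin{lemma}\label{tangent}
Let $x,y\in X(K)$. Then $\chi(h)=0$, and $\chi(x)=\chi(y)$ if $y\in T_x$. If $(x,y)$ is a bad pair, then:
\begin{enumerate}
\item the line through $x$ and $y$ meets $X$ in three points $x,y,z$, at which $\chi$ takes three different values;
\item $X\cap T_x\cap T_y$ has no point over an extension of degree prime to $3$;
\item every plane through $x$ and $y$ defined over $K$ meets $X$ in a smooth curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{exponent} gives $\chi(h)=0$. If $y\in T_x$ and $y\neq x$, then $2x+y=h$, so $\chi(x)=\chi(y)$. This implies (i) and (ii).

In (iii), the curve meets a line transversally in the rational points $x,y,z$. Hence it is reduced and all its geometric components are defined over $K$. If it is singular, it therefore has a singular point $u$ over an extension $L$ of degree at most $2$. The plane lies in $T_u$, so $\chi_L(x)=\chi_L(u)=\chi_L(y)$, a contradiction.
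\end{proof}

Let $(x,y)$ be a bad pair and put $W=T_x\cap T_y$. Then $\dim W=d$ and $V=Kx\oplus Ky\oplus W$. After scaling $F$ and the vector representing $x$, we have
\begin{equation}\label{normal}
F(ax+by+w)=ab\,(a+b+\ell(w))+aQ_1(w)+bQ_2(w)+C(w),
\end{equation}
where $\ell$ is linear, the $Q_i$ are quadratic and $C$ is cubic. For $w\neq0$ the plane with basis $x,y,w$ meets $X$ in the curve
$$E_w:\quad ab\,(a+b+\ell(w)s)+(aQ_1(w)+bQ_2(w))s^2+C(w)s^3=0.$$
Its reduction $\bar E_w$ is always taken with respect to this basis.

Put $c=-(a+b+\ell)$. The tangent hyperplanes at $y,x,z$ are $a=0$, $b=0$, $c=0$, and $F+abc$ vanishes to order two along the line. Thus permuting $x,y,z$ amounts to permuting $a,b,c$. Identify the three pairwise intersections of the tangent hyperplanes with $W$ by projection from the line. The restrictions of $F$ to them are
\begin{equation}\label{three}
C,\qquad C'=C-\ell Q_1,\qquad C''=C-\ell Q_2 .
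\end{equation}
By Lemma \ref{tangent}(ii), the next lemma applies to each of these forms.

\subsection{The norm of an anisotropic cubic form}

The following is a variant of results of Springer \cite{Sp} (see also \cite{Coray}).

\begin{lemma}\label{springer}
Let $C$ be a cubic form on a $K$-vector space $W$ which has no non-trivial zero over any extension of degree prime to $3$.
\begin{enumerate}
\item The function $\|w\|=|C(w)|^{1/3}$ is a norm on $W$, and it bounds $C$.
\item Choose an orthogonal basis whose members $e$ satisfy $v(C(e))\in\{0,1,2\}$. Let $W_j$ be the span of those with $v(C(e))=j$, and let $d_j=\dim W_j$. Then $\pi^{-j}C|_{W_j}$ reduces to an anisotropic form $c_j$ over $k$. In particular $d_j\leq3$.
\item If $d_j\geq2$, then every element of $K$ of valuation $j$ is a value of $C|_{W_j}$.
\item If $\dim W\geq4$ and $\psi:K^*\to\Z/3$ is a non-trivial homomorphism, then $\psi\circ C$ is not constant on $W\setminus\{0\}$.
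\end{enumerate}
\end{lemma}

\begin{proof}
(i) The restriction of $C$ to a two-dimensional subspace is irreducible, so its Newton polygon is a segment. This gives the ultrametric inequality. It also gives the required bound for all monomials involving at most two variables.

Suppose that the coefficient $t$ of $u_1u_2u_3$ satisfies $|t|>\|e_1\|\|e_2\|\|e_3\|$. Over a highly ramified extension of degree prime to $3$ we can rescale $e_1,e_2,e_3$ so that their norms are as close to each other as we like. The form on their span then reduces to $u_1u_2u_3$. It has a zero by Hensel's lemma, a contradiction.

(ii) The form $c_j$ is anisotropic because the basis is orthogonal. The bound on $d_j$ follows from the Chevalley--Warning theorem.

(iii) The restriction $f$ of $c_j$ to a plane is irreducible, hence separable. For $t\in k^*$ the cubic curve $f(u_1,u_2)=tu_3^3$ is smooth, so it has a $k$-point, and $u_3\neq0$ there. Thus $f$ takes the value $t$. We conclude because principal units are cubes.

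(iv) Some $d_j$ is at least $2$, and $d_i\neq0$ for some $i\neq j$. If $\psi\circ C$ is constant, then $\psi$ kills the units by (iii). Comparing $W_i$ with $W_j$ then gives $\psi(\pi)=0$.
\end{proof}

\section{Plane sections with bad reduction}\label{s-bad}

If $E$ is a smooth plane section with Jacobian $J$ and a rational point, then $\chi$ induces a homomorphism $J(K)=A_0(E)\to\Z/3$.

\begin{lemma}\label{disc}
Let $u,u'$ be rational points of a linear section of $X$ of positive dimension. Assume that, for some lattice, they reduce to smooth points of the reduction. Then $\chi(u)=\chi(u')$ in each of the following cases:
\begin{enumerate}
\item $u$ and $u'$ have the same reduction;
\item the section is a plane curve, and both points reduce to one component of the smooth locus which is geometrically isomorphic to $\mathbb A^1$.
\end{enumerate}
In particular $\chi$ is locally constant on $X(K)$.
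\end{lemma}

\begin{proof}
In (i) we can choose a plane through $u,u'$ whose reduction is not tangent at the common reduction of the two points. So in both cases we may assume that the section is a plane curve $E$. By Lemma \ref{tangent}(iii) we may assume that $E$ is smooth.

The map $E\to J$, $P\mapsto P-u'$, extends to a morphism from the smooth locus of the plane model to the N\'eron model of $J$. In case (i) the class $u-u'$ thus reduces to $0$. In case (ii) it reduces into the unipotent radical, since $\mathbb A^1$ has no non-constant map to a semi-abelian variety. Either way $u-u'$ lies in a pro-$p$ subgroup of $J(K)$, so it is divisible by $3$.

For the last assertion, note that every point of $X(K)$ has smooth reduction for a suitable lattice.
\end{proof}

\begin{proposition}\label{tate}
Let $E$ be a smooth plane section of $X$ with non-integral $j$-invariant. Then $\chi$ is constant on $E(K)$.
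\end{proposition}

\begin{proof}
Suppose not. After an extension of $2$-power degree, $J$ is a Tate curve $\mathbb G_m/q^\Z$ with $n=v(q)\geq200$. We keep $K$ fixed from now on.

By Lemma \ref{disc}, the set of planes containing a bad pair is compact. Their sections are smooth, so their $j$-invariants are bounded. We may therefore choose $E$ with $n$ maximal among the plane sections which contain a bad pair and whose Jacobian is a Tate curve.

\textit{Step 1. A triangular model of $E$.} Choose an origin and identify $E(K)$ with $K^*/q^\Z$. Let $\nu:E(K)\to\Z/n$ be induced by the valuation. The sum of the values of $\nu$ at three collinear points is a constant $\lambda$. Choose $x$ with $3\nu(x)-\lambda\in\{-1,0,1\}$. The differences of points in two adjacent fibres of $\nu$ generate $J(K)$. Hence there is a point $y$ with
$$\chi(y)\neq\chi(x),\qquad \nu(y)-\nu(x)\in\{\lfloor n/3\rfloor,\lfloor n/3\rfloor+1\}.$$
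Let $z$ be the third point on the line. Then $\nu(x),\nu(y),\nu(z)$ cut $\Z/n$ into three arcs, whose lengths $n_0,n_1,n_2$ differ from $n/3$ by at most $3$.

Put $F$ in the form \eqref{normal} and write $E=E_{w_0}$. Over a finite extension, scale $w_0$ so that $\ell,Q_1,Q_2,C$ take integral values at $w_0$, at least one of which is a unit. The points $x,y,z$ lie on different components of the N\'eron model. Hence they lie on different components of $\bar E_{w_0}$, which must be the union of its three tangent lines at these points. So $Q_1(w_0)$, $Q_2(w_0)$, $C(w_0)$ reduce to zero and $\ell(w_0)$ is a unit. We can therefore return to $K$ and assume that $\ell(w_0)=1$. The reduction $\bar E_{w_0}$ is then the triangle $abc=0$.

Let $m>0$ be the smallest valuation of $C(w_0)$, $C'(w_0)$, $C''(w_0)$. By \eqref{three}, $\pi^m$ divides $Q_1(w_0)$ and $Q_2(w_0)$. Near the node $a=b=0$ the curve is given by
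$$ab(1+a+b)+aQ_1(w_0)+bQ_2(w_0)+C(w_0)=0.$$
The left-hand side has a unique critical point with $a,b\in\pi\OO$, and its coordinates lie in $\pi^m\OO$. The critical value is thus congruent to $C(w_0)$ modulo $\pi^{2m}$. Its valuation is the thickness of the node. The same holds at the other two nodes, with $C'$ and $C''$.

The three thicknesses are the $n_i$, because resolving the nodes gives the $n$-gon. It follows that $m=\min n_i\geq63$. Since all $n_i\leq m+6<2m$, the valuations of $C(w_0)$, $C'(w_0)$, $C''(w_0)$ are exactly the $n_i$. After permuting $x,y,z$, we assume that $n_0=v(C(w_0))$ is the largest of them.

\textit{Step 2. The vector $w_0$ has minimal norm in $w_0+\ker\ell$.} Let $\|\cdot\|$, $\|\cdot\|'$, $\|\cdot\|''$ be the norms of $C,C',C''$. They agree on $\ker\ell$. Suppose that $\ell(w)=1$ and $\|w\|<\|w_0\|$. Then $\|w-w_0\|=\|w_0\|$, which is at most $\|w_0\|'$ and $\|w_0\|''$. Hence $\|w\|'\leq\|w_0\|'$ and $\|w\|''\leq\|w_0\|''$.

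So $E_w$ also reduces to the triangle. By the computation in Step 1, its first node is thicker than that of $E$, and the other two are at least as thick. As $E_w$ contains $x$ and $y$, this contradicts the maximality of $n$.

\textit{Step 3. Moving the plane.} Let $\Lambda=\{u\in\ker\ell:\|u\|\leq|\pi|^{-2}\|w_0\|\}$. On $w_0+\Lambda$ the forms $C,C',C''$ are polynomials with coefficients divisible by $\pi^{m-6}$, by Lemma \ref{springer}(i). The same then holds for $Q_1$ and $Q_2$. By Step 2,
$$n_0-3\leq v(C(w))\leq n_0\qquad\text{for }w\in w_0+\pi\Lambda.$$
In the affine chart $\ell=1$ the equation of $X$ is
\begin{equation}\label{chart}
ab(1+a+b)+aQ_1(w)+bQ_2(w)+C(w)=0.
\end{equation}
Call a scalar \emph{central} if its valuation differs from $m/2$ by at most $10$. Fix a central $a\in K$ and divide \eqref{chart} by $a$. As a polynomial in $(b,w)\in\OO\times(w_0+\Lambda)$, the result reduces to $b(1+b)$. For every $w\in w_0+\pi\Lambda$ there is therefore a unique solution $b\in\pi\OO$. By Lemma \ref{disc}(i), the value of $\chi$ at the point $(a,b,w)$ does not depend on $w$. Moreover $v(Q_2(w))>v(a)$ and $v(aQ_1(w))>n_0$, so
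$$ab\approx-C(w),$$
where $\approx$ denotes equality up to a principal unit. The same statements hold with $a$ and $b$ exchanged.

Let $P(a)\in E$ be the point obtained for $w=w_0$. As $a$ runs through the central elements of $\bar K$, these points form an annulus with coordinate $a$. It lies in the formal fibre of the node $a=b=0$ and separates its two ends. Under Tate's uniformisation it is therefore the isomorphic image of an annulus in $\mathbb G_m$ centred at $0$. Two coordinates on an annulus agree up to inversion, a constant and a function with principal unit values. Hence there is a non-trivial homomorphism $\psi:K^*\to\Z/3$ such that $\chi(P(a))-\psi(a)$ is independent of the central element $a\in K$.

Now take $w\in w_0+\pi\Lambda$ and $a\in K$ with $v(a)=\lfloor m/2\rfloor$. Move from $P(a)$ to the point $(a,b,w)$, keeping $a$ fixed. Then $b$ is central. Keeping $b$ fixed, move back to a point $(a',b,w_0)$. We have $a'\approx aC(w_0)/C(w)$, so $a'$ is central and this point is $P(a')$. Neither move changes $\chi$. Consequently
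\begin{equation}\label{psi}
\psi(C(w))=\psi(C(w_0))\qquad\text{for all }w\in w_0+\pi\Lambda.
\end{equation}

\textit{Step 4. Conclusion.} Let $u=tw_0+u'$ be a non-zero vector of $W$, with $u'\in\ker\ell$. If $\|u'\|\leq\|tw_0\|$, then $u/t\in w_0+\pi\Lambda$. Otherwise scale $u$ so that $\|w_0\|<\|u'\|\leq|\pi|^{-1}\|w_0\|$. Then $u'\in\pi\Lambda$, and $C(u)\approx C(u')\approx C(w_0+u')$ by \eqref{perturb}. So \eqref{psi} shows that $\psi\circ C$ is constant on $W\setminus\{0\}$. This contradicts Lemma \ref{springer}(iv).
\end{proof}

\begin{corollary}\label{singular}
Suppose that a plane section has singular reduction for some lattice, and that two of its rational points $u,u'$ reduce to the same component of the smooth locus. Then $\chi(u)=\chi(u')$.
\end{corollary}

\begin{proof}
By Lemma \ref{tangent}(iii) we may assume that the section is smooth. If all singularities of the reduction are nodes, Proposition \ref{tate} applies. Otherwise the reduction is a cuspidal cubic, a conic with a tangent line, three concurrent lines, or a line together with a double line. In these cases Lemma \ref{disc}(ii) applies.
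\end{proof}

\section{Plane sections with good reduction}\label{s-good}

In this section $(x,y)$ is a bad pair and $F$ is in the form \eqref{normal}. We decompose $W=W_0\oplus W_1\oplus W_2$ as in Lemma \ref{springer}. We extend the norm of $C$ to $V$ by
$$\|ax+by+w\|=\max(|a|,|b|,\|w\|),$$
and call this the \emph{norm of the bad pair}.

\begin{proposition}\label{bounded}
The norm of a bad pair bounds $F$.
\end{proposition}

\begin{proof}
We show that
\begin{equation}\label{pointwise}
\max\bigl(|\ell(w)|,\,|Q_1(w)|^{1/2},\,|Q_2(w)|^{1/2}\bigr)\leq|C(w)|^{1/3}
\end{equation}
for all $w$ defined over an extension of degree prime to $3$. This suffices. Indeed, applied to basis vectors it bounds $\ell$ and the diagonal coefficients of the $Q_i$. Applied to $e+te'$, with $e,e'$ basis vectors and $\|te'\|$ arbitrarily close to $\|e\|$, it bounds the remaining coefficients.

Suppose that \eqref{pointwise} fails. After extending $K$ by a degree prime to $3$ and scaling $w$, we may assume that $w\in W$ and that the left-hand side is $1$. Then
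$$\bar E_w:\quad ab(a+b+\bar\ell s)+(a\bar Q_1+b\bar Q_2)s^2=0,$$
where $\bar\ell,\bar Q_1,\bar Q_2$ are not all zero. If $\bar Q_1=\bar Q_2=0$, this is a triangle, contrary to Proposition \ref{tate}. So $o=(0:0:1)$ is a smooth point. By Lemma \ref{disc}(i), $\chi$ takes one value $\chi(o)$ on the points reducing to $o$.

If $\bar Q_1\neq0$, the point $(-C(w)/Q_1(w):0:1)$ lies in $T_x$ and reduces to $o$. If $\bar Q_1=0$, the line $b=0$ is a component of $\bar E_w$ containing $o$ and the reduction of $x$. By Lemma \ref{tangent} and Corollary \ref{singular} respectively, $\chi(x)=\chi(o)$. In the same way $\chi(y)=\chi(o)$, a contradiction.
\end{proof}

\begin{proposition}\label{nozero}
We have $W_0=0$. Consequently $d_1,d_2\geq1$ and $d_1+d_2\geq4$.
\end{proposition}

\begin{proof}
Suppose that $e$ is a basis vector of $W_0$. Let $\Pi$ be the span of $x,y,e$ and put $E=E_e$. Its equation is integral by Proposition \ref{bounded}, and $C(e)$ is a unit. So neither of the tangent lines $a=0$, $b=0$ is contained in $\bar E$. It follows that $x$ and $y$ reduce to the same component. By Corollary \ref{singular}, $\bar E$ is smooth.

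By Lang's theorem, the norm $J(L)\to J(K)$ is then surjective for every finite unramified extension $L/K$. To reach a contradiction, it is enough to find one such $L$ for which $\chi_L$ is constant on $E(L)$. Since $d\geq4$, one of the following two cases occurs.

\textit{Case 1: $d_j\geq2$ for some $j\in\{1,2\}$.} Let $L$ be unramified of degree $3$, and let $W'\subset W_j\otimes L$ be the span of two basis vectors. Let $u,u'\in E(L)$ be represented by vectors of norm $1$. By Lemma \ref{disc}(i) we may assume that their reductions differ. The tangent lines to $\bar E$ at these two points then differ as well.

For $0\neq w\in W'$ we have $|dF_u(w)|\leq\|w\|$ by \eqref{perturb}. The inequality is strict, because $\|w\|\notin|L^*|$. The same holds for $u'$. The restrictions of $dF_u$ and $dF_{u'}$ to $\Pi$ are independent modulo $\pi$. Hence there is a linear map $\varphi:W'\to\Pi\otimes L$ with
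$$w+\varphi(w)\in T_u\cap T_{u'},\qquad \|\varphi(w)\|<\|w\|\quad\text{for }w\neq0.$$
The binary form $\pi^{-j}F(w+\varphi(w))$ reduces to a restriction of $c_j$. This restriction is irreducible over $k$, so it has a simple zero over the residue field of $L$. By Hensel's lemma $X\cap T_u\cap T_{u'}$ has an $L$-point. Thus $\chi_L(u)=\chi_L(u')$.

\textit{Case 2: $d_0\geq2$.} Let $S\supset E$ be the cubic surface cut out by the span of $\Pi$ and a second basis vector of $W_0$. Its reduction $\bar S$ has the smooth plane section $\bar E$. It is not a cone. Indeed, its vertex would be unique, hence rational. It would also lie in the tangent planes $a=0$ and $b=0$, and so give a zero of $c_0$.

If $\bar S$ is smooth, then $S$ contains a line over an unramified extension $L$. The function $\chi_L$ is constant on this line, and every tangent plane meets the line. By Lemma \ref{tangent}, $\chi_L$ is constant on $S(L)$.

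Otherwise choose $L$ unramified, with residue field $k'$, such that $\bar S$ has a singular point $P$ over $k'$ and $\#\bar E(k')\geq10$. In coordinates with $P=(1:0:0:0)$ and $\bar E=\bar S\cap\{u_0=0\}$, the equation of $\bar S$ is
$$u_0G_2(u_1,u_2,u_3)+G_3(u_1,u_2,u_3)=0,\qquad G_2\neq0.$$
Let $u,u'\in E(L)$ have distinct reductions at which $G_2\neq0$. Consider the plane through $u$, $u'$ and a lift of $P$. The reduction of its section is singular at $P$. Its open subset $G_2\neq0$ is smooth and irreducible, and contains the reductions of $u$ and $u'$. By Corollary \ref{singular}, $\chi_L(u)=\chi_L(u')$.

Up to a constant, $\chi_L|_{E(L)}$ is induced by a homomorphism $\bar E(k')\to\Z/3$. We have shown that it is constant outside the at most six zeros of $G_2$ on $\bar E$. As $\#\bar E(k')\geq10$, it is constant.
\end{proof}

\section{Proof of the main theorem}\label{s-proof}

\subsection{The special fibre of a bad pair}

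Assume that $K$ contains the cube roots of unity, and let $(x,y)$ be a bad pair. Choose $\varpi\in\bar K$ with $\varpi^3=\pi$. The vectors $x,y$, together with the vectors $\varpi^{-j}e$ for $e$ in the basis of $W_j$, form an orthonormal basis of $V\otimes K(\varpi)$.

In this basis $F$ is integral, by Proposition \ref{bounded}. Give the coordinates on $W_j$ the weight $j$. The coefficient of a monomial of weight $r$ lies in $\varpi^{-r}K$, so it reduces to zero unless $3\mid r$. By Proposition \ref{nozero}, the reduction of $F$ is
\begin{equation}\label{fibre}
\bar F=ab(a+b)+aB_1(\sigma,\theta)+bB_2(\sigma,\theta)+c_1(\sigma)+c_2(\theta),
\end{equation}
where $\sigma\in k^{d_1}$, $\theta\in k^{d_2}$, and $B_1,B_2$ are bilinear.

The form $\bar F$ is invariant under the action $(a,b,\sigma,\theta)\mapsto(a,b,\zeta\sigma,\zeta^2\theta)$ of $\mu_3$. Since $c_1$ and $c_2$ are anisotropic, the hypersurface $Y=\{\bar F=0\}$ has exactly three rational fixed points. They are the reductions of $x,y,z$, and they are smooth points of $Y$.

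Given a basis $(f_i)$ with coordinates $(u_i)$, call real numbers $(\lambda_i)$ \emph{admissible} if $\lambda_i+\lambda_j+\lambda_l\leq0$ for every monomial $u_iu_ju_l$ occurring in $\bar F$.

\begin{lemma}\label{stable}
Let $(\lambda_i)$ be admissible and not all zero.
\begin{enumerate}
\item If the basis consists of $k$-rational eigenvectors of $\mu_3$, then $\sum\lambda_i<0$.
\item For an arbitrary basis over $\bar k$, we have $\sum\lambda_i\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $\lambda_1>0$. The form $\bar F$ vanishes on the span of the $f_i$ with $\lambda_i>0$. Each such $f_i$ is therefore one of the three rational fixed points. The line joining these is not contained in $Y$, so $\lambda_i\leq0$ for $i\neq1$. As $f_1$ is a smooth point, some monomial $u_1^2u_j$ with $j\neq1$ occurs in $\bar F$. Hence $\sum\lambda_i\leq\lambda_1+\lambda_j\leq-\lambda_1<0$.

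(ii) If $\sum\lambda_i>0$, then subtracting the mean of the $\lambda_i$ shows that $\bar F$ is unstable for the special linear group. By Kempf's theorem \cite{Kempf}, an unstable form over a perfect field has a canonical destabilising weighted flag. This flag is defined over the ground field and is preserved by the linear automorphisms of the form. We can thus split it by $k$-rational eigenvectors of $\mu_3$. This gives non-zero admissible weights of sum zero, contrary to (i).
\end{proof}

The link between semistable reductions and minimal equations, which underlies the next proof, is due to Koll\'ar \cite{Ko97}.

\begin{proposition}\label{ramified}
Assume that $\mu_3\subset K$ and that there is a bad pair over $K$. Let $L/K$ be a finite extension whose ramification index is divisible by $3$. Then $\chi_L$ is constant on $X(L)$. Its value is $0$.
\end{proposition}

\begin{proof}
Let $\|\cdot\|$ be the norm of the bad pair $(x,y)$ over $K$, extended to $V\otimes L$. Its non-zero values lie in $|L^*|$. Suppose that there is also a bad pair over $L$. Its norm bounds the scalar multiple of $F$ used in \eqref{normal}. Rescale it by the corresponding real factor to a norm $\|\cdot\|'$ bounding $F$. Let $\bar F'$ be the form \eqref{fibre} of this second pair.

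By Proposition \ref{nozero}, the values of $\|\cdot\|'$ meet three different cosets of $|L^*|$. So the two norms differ. Choose a common orthogonal basis $(f_i)$ of $V\otimes L$ and put
$$\lambda_i=\log\bigl(\|f_i\|'/\|f_i\|\bigr).$$
After rescaling over $\bar K$, the $f_i$ reduce to a basis for each of the two reductions. For $\|\cdot\|'$ they can be rescaled to reduce to rational eigenvectors, because exactly one of the three components of an $L$-rational vector has maximal norm.

If $u_iu_ju_l$ occurs in $\bar F'$, then its coefficient in $F$ has absolute value $\|f_i\|'\|f_j\|'\|f_l\|'$. This is at most $\|f_i\|\|f_j\|\|f_l\|$. Thus $(\lambda_i)$ is admissible for $\bar F'$, and $\sum\lambda_i<0$ by Lemma \ref{stable}(i). In the same way $(-\lambda_i)$ is admissible for $\bar F$, and $\sum\lambda_i\geq0$ by Lemma \ref{stable}(ii). This contradiction shows that $\chi_L$ is constant. Its value is $\chi_L(x)=[L:K]\chi(x)=0$.
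\end{proof}

\subsection{A twisted cubic}

\begin{lemma}\label{cubic}
After an extension of $k$ of degree prime to $3$, there are $\alpha,\beta\in k^*$ and non-zero vectors $\sigma,\theta$ such that the curve
$$T\longmapsto(\alpha,\ \beta T^3,\ T\sigma,\ T^2\theta)$$
lies in $Y$.
\end{lemma}

\begin{proof}
We first look for non-zero $\sigma,\theta$ and a scalar $\mu$ with
\begin{equation}\label{mu}
\mu\,\bigl(\mu+B_1(\sigma,\theta)\bigr)\bigl(\mu+B_2(\sigma,\theta)\bigr)=c_1(\sigma)c_2(\theta).
\end{equation}
If $d_1=3$, fix $\theta\neq0$. Then \eqref{mu} is a homogeneous cubic equation in the four variables $(\mu,\sigma)$. By Chevalley--Warning it has a non-trivial solution over $k$, and necessarily $\sigma\neq0$. The case $d_2=3$ is symmetric.

Otherwise $d_1=d_2=2$, and \eqref{mu} defines a triple cover of $\PP^1\times\PP^1$. If some geometric component is defined over an extension of degree at most $2$, we apply the Lang--Weil estimate. If not, the components are $\mu=\mu_i(\sigma,\theta)$ for three conjugate bilinear forms $\mu_i$. The span of their differences is defined over $k$ and has dimension at most $2$. Two bilinear forms have a common zero on $\PP^1\times\PP^1$ over an extension of degree at most $2$. At this zero the $\mu_i$ take a common value, which is therefore rational over that extension.

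In all cases the right-hand side of \eqref{mu} is non-zero. Indeed, we have extended $k$ only when $c_1$ and $c_2$ are binary, and an irreducible binary cubic stays irreducible in extensions of degree prime to $3$. Omitting the arguments $\sigma,\theta$, put
$$\alpha=-\frac{c_1}{\mu+B_1},\qquad\beta=-\frac{c_2}{\mu+B_2}.$$
Then $\alpha\beta=\mu$, and the restriction of $\bar F$ to the curve is
$$T^3\bigl(\alpha(\alpha\beta+B_1)+c_1\bigr)+T^6\bigl(\beta(\alpha\beta+B_2)+c_2\bigr)=0.\qedhere$$
\end{proof}

This curve may pass through singular points of $Y$. We therefore lift it only to the ambient projective space, and intersect the lift with $X$.

\begin{theorem}\label{constant}
If $p\neq3$ and $d\geq4$, then every homomorphism $\chi:\CH_0(X)\to\Z/3$ is constant on $X(K)$.
\end{theorem}

\begin{proof}
Suppose that $(x,y)$ is a bad pair. After an unramified extension of degree prime to $3$, we may assume that $\mu_3\subset K$ and that the curve of Lemma \ref{cubic} is defined over $k$. Lift $\alpha,\beta$ to $\OO$, and lift $\sigma,\theta$ to vectors of $W_1,W_2$ with integral coordinates. For $\delta\in\{0,1\}$ consider the morphism of degree $3$
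$$\gamma:\PP^1_K\to\PP(V),\qquad\gamma(t)=\alpha x+\pi(\beta t^3+\delta t^2)y+t\sigma+t^2\theta .$$
Put $T=\varpi t$. In the orthonormal basis, $\gamma$ has the coordinates
$$(\alpha,\ \beta T^3+\delta\varpi T^2,\ T\sigma,\ T^2\theta).$$
So $\Phi=\varpi^{-1}F(\gamma)$ is a polynomial in $T$ with integral coefficients. Changing $\delta$ from $0$ to $1$ adds to its reduction $\bar\Phi$ the polynomial
$$T^2\,\frac{\partial\bar F}{\partial b}(\alpha,\beta T^3,T\sigma,T^2\theta)=\alpha^2T^2+\dots\neq0.$$
We can thus choose $\delta$ with $\bar\Phi\neq0$.

Since $F(\gamma)\in K[t]$, the coefficient of $T^i$ in $\Phi$ lies in $\varpi^{-i-1}K$. Therefore $\bar\Phi$ is a linear combination of $T^2$, $T^5$ and $T^8$. Count the nine geometric points of $\gamma^*X$ with multiplicity. The number of those with $|T|<1$ is congruent to $2$ modulo $3$. The number of those with $|T|>1$, including $T=\infty$, is congruent to $1$.

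Consider a closed point of $\gamma^*X$ with residue field $L$, and let $u\in X(L)$ be its image.
\begin{itemize}
\item If $|T|=1$, then $v(t)=-1/3$. So $\chi_L(u)=0$ by Proposition \ref{ramified}.
\item If $|T|<1$, then $u=ax+by+w$ with $|a|=1$, $|b|<1$ and $\|w\|<1$. If $w=0$, then $u=x$. Otherwise $E_w$ reduces to the three concurrent lines $ab(a+b)=0$, by Proposition \ref{bounded}. Both $u$ and $x$ reduce to smooth points on the line $b=0$. By Lemma \ref{disc}(ii), $\chi_L(u)=\chi_L(x)=[L:K]\chi(x)$.
\item If $|T|>1$, the same argument applied to $\gamma/T^3$ gives $\chi_L(u)=[L:K]\chi(y)$.
\end{itemize}
The cycle $\gamma_*\gamma^*X$ has class $3h$. Summing up, we obtain $0=\chi(3h)=2\chi(x)+\chi(y)$. Hence $\chi(x)=\chi(y)$, a contradiction.
\end{proof}

\subsection{From rational points to zero-cycles}

\begin{theorem}\label{main}
Assume that $p\neq3$. Then $A_0(X)=0$ if $d\geq5$, and $2A_0(X)=0$ if $d=4$.
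\end{theorem}

\begin{proof}
By Lemma \ref{exponent} it suffices to show that $A_0(X)=3A_0(X)$. As $A_0(X)$ is a direct summand of $\CH_0(X)$, we must show that every $\chi:\CH_0(X)\to\Z/3$ kills every zero-cycle $Z$ of degree $0$.

We are free to extend $K$ by a degree prime to $3$. Passing to the fixed field of a Sylow $3$-subgroup, we may assume that the residue fields of the points of $Z$ lie in a Galois extension of $3$-power degree. We may also assume that either $X(K)\neq\emptyset$, or $X$ has no point over an extension of degree prime to $3$.

Suppose that $x\in X(K)$. Theorem \ref{constant}, applied over the residue field of a closed point $P$, gives $\chi(P)=\deg(P)\chi(x)$. Hence $\chi(Z)=0$.

In the other case Lemma \ref{springer} applies to $F$ itself and gives $V=V_0\oplus V_1\oplus V_2$. Choose $i\neq j$ with $\dim V_j\geq2$ and $V_i\neq0$. We claim that every cubic extension $M/K$ is the residue field of the intersection of $X$ with a line. If $M$ is unramified, take the line spanned by two basis vectors of $V_j$. Otherwise $M=K(\sqrt[3]{\pi'})$ for a uniformiser $\pi'$. Let $e$ be a basis vector of $V_i$. By Lemma \ref{springer}(iii) there is $w\in V_j$ with $F(w)=-\pi'^{\,j-i}F(e)$. The polynomial
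$$F\bigl(w+s\,\pi'^{\,(j-i)/3}e\bigr)/F(w)\in M[s]$$
is integral. Its two middle coefficients are zero or have valuation outside $\Z$, so it reduces to $1-s^3$. It thus has a root in $M$, which proves the claim.

Let $P$ be a point of $Z$. Its residue field $L$ contains a cubic extension $M$ of $K$. By the claim there is $u\in X(M)$ with $\chi_M(u)=\chi(h)$. Theorem \ref{constant} over $L$ gives
$$\chi(P)=\chi_L(u)=[L:M]\,\chi(h)=\frac{\deg P}{3}\,\chi(h).$$
Again $\chi(Z)=0$.
\end{proof}

\section{The remaining cases}\label{s-rest}

\begin{remark}
For $p=3$, Lemma \ref{exponent} still holds, but the proof of Lemma \ref{disc} breaks down, and all later steps depend on it. For threefolds, the form $C$ in \eqref{normal} can be the norm form of a cyclic cubic extension, for which the conclusion of Lemma \ref{springer}(iv) is false. Finally, Propositions \ref{nozero} and \ref{ramified} use norms from extensions of degree divisible by $3$. This is why we obtain rational equivalence rather than $R$-equivalence.
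\end{remark}

For a cubic fourfold and $p\neq3$, the equality $A_0(X)=3A_0(X)$ shows that $A_0(X)$ is generated by the classes $3P-\deg(P)h$. Such a class vanishes unless the quadratic form in the proof of Lemma \ref{exponent} is the anisotropic form of dimension $4$ over the residue field of $P$.

\begin{question}
Do these classes always vanish on a smooth cubic fourfold over a $p$-adic field?
\end{question}

\end{document}
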